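\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BV}{\mathbf{BV}}
\newcommand{\tv}{\mathop{\rm TV}}

\title{Global existence of solutions for an isothermal flow:\\ a gas focusing at the origin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider radially symmetric flows of an inviscid isothermal gas in the whole of $\R^d$, $d\ge2$, with no solid core. We prove the global existence of weak entropic solutions for large initial data that have finite energy and locally bounded variation and are bounded near the origin. On every shell of gas, density and velocity keep a bounded variation and the density stays away from zero, whatever happens at the focus.
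\end{abstract}

\noindent\textit{2020 Mathematics Subject Classification:} 35L65, 35L67, 35Q31, 76N10.

\section{Introduction}

Weak solutions to hyperbolic conservation laws are best understood when they have bounded variation \cite{Bressan,Dafermos}: shocks then lie on curves, along which the jump and entropy conditions hold pointwise. For \emph{large} data, such solutions are known for very few systems. The classical example is the planar flow of an isothermal gas, treated by Nishida \cite{Nishida}. Here we construct such solutions for the radial flows of the same gas in the \emph{whole} space, where converging waves focus at the origin.

Let $\rho\ge0$ be the density and $\mathbf u$ the velocity, and normalize the sound speed to $1$. The Euler equations are
\begin{equation}\label{euler}
\left\{\begin{array}{l}
\rho_t+\operatorname{div}(\rho\mathbf u)=0\,,\\
(\rho\mathbf u)_t+\operatorname{div}(\rho\mathbf u\otimes\mathbf u)+\nabla\rho=0\,,
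\end{array}\right.
\end{equation}
for $t>0$ and $\mathbf z\in\R^d$, $d\ge2$. We look for solutions of the form $\rho=\rho(t,r)$, $\mathbf u=u(t,r)\,\mathbf z/r$, where $r=|\mathbf z|$, with initial data
\begin{equation}\label{data}
(\rho,u)(0,r)=(\rho_o,u_o)(r)\,.
\end{equation}

Makino, Mizohata and Ukai \cite{MMU} extended Nishida's theorem to radial flows outside a solid ball. The ball cannot be removed from their estimate, because the geometric source $(d-1)/r$ has infinite variation near $r=0$. The obstruction is real: Jenssen and Tsikkou \cite{JT} found radial solutions of \eqref{euler} whose density blows up at the origin. Tsuge \cite{Tsuge} included the origin for particular data, by a modified Glimm scheme. For general data we know of no global existence theorem for radial isothermal flows in the whole space.

For the pressure $\rho^\gamma$ with $\gamma>1$, the origin has been reached by compensated compactness. Bounded solutions exist for some outgoing data \cite{HLY}, and finite-energy solutions exist for general data \cite{LW,CP,Schrecker,CW}. These results leave out $\gamma=1$, and they give no bound on the variation and no positive lower bound on the density.

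Our result is Theorem~\ref{thm:main}. It provides a global weak solution of \eqref{euler} in $\R^d$, with no restriction on the size of the data or on the sign of the velocity. Roughly speaking, the irregularity produced at the focus does not spread: the gas between any two material spheres has bounded variation and contains no vacuum, on every bounded time interval.

The proof rests on an idea of Amadori, Baiti, Corli and Dal Santo \cite{ABCD}, who studied a planar isothermal flow with two phase interfaces. In their front-tracking scheme a small reflected wave is not emitted. It stays attached to the interface, with which it forms a \emph{composite wave}; this is possible because the waves of an isothermal gas commute. They also use the damping of reflected waves to obtain a functional that decreases strictly for large data. In our scheme every shock carries its own reflected waves in this way, and releases them only at discrete times. As a result, the number of shocks is bounded independently of the size of the rarefaction fronts.

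Two further ingredients allow us to remove the core. The first is an upper bound for the Riemann invariants away from the origin, which comes from the flux of energy through rarefaction fronts. The second is an \emph{interior} estimate of the variation. We bound the amount of waves that cross a shell by the room that rarefactions need in order to spread, plus a small multiple of the functional and of its decrease in a larger shell. The spreading of rarefactions was used for small oscillations by Glimm and Lax \cite{GL} and by Bressan and Colombo \cite{BC}. Here it is measured by an exact identity, and the bound on the number of shocks makes it available directly for the approximate solutions.

The plan is the following. Section~\ref{sec:main} contains the statement. Composite waves are introduced in Section~\ref{sec:riemann}, and approximate solutions in an annulus are built in Section~\ref{sec:approx}. Section~\ref{sec:inter} deals with the interactions and with the consistency of the scheme. In Section~\ref{sec:var} we prove the estimates that do not depend on the annulus. The limit is taken in Section~\ref{sec:conv}, which ends with a comparison with earlier results. In Appendix~\ref{app} we show that a cavity at the origin cannot persist.

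\section{Main Result}\label{sec:main}

A pair $(\rho,u)$, with $\rho\ge0$ and $r^{d-1}\rho(1+u^2)$ locally integrable on $[0,\infty[^2$, is a \emph{weak solution} of \eqref{euler}, \eqref{data} if
\begin{equation}\label{weak1}
\iint\rho\,(\varphi_t+u\varphi_r)\,r^{d-1}dr\,dt+\int\rho_o\,\varphi(0,r)\,r^{d-1}dr=0
\end{equation}
for every $\varphi\in C_c^\infty([0,\infty[^2)$, and
\begin{equation}\label{weak2}
\iint\rho\Bigl(u\varphi_t+(u^2+1)\varphi_r+\frac{d-1}{r}\varphi\Bigr)r^{d-1}dr\,dt+\int\rho_ou_o\,\varphi(0,r)\,r^{d-1}dr=0
\end{equation}
for every such $\varphi$ with $\varphi(t,0)=0$. Averaging the test functions over spheres shows that this is the distributional formulation of \eqref{euler} in $\R^d$, origin included; see \cite{Schrecker}.

We normalize the density at infinity to $1$ and set
\[
E(\rho,u)=\int_0^\infty\Bigl(\frac{\rho u^2}{2}+\rho\log\rho-\rho+1\Bigr)r^{d-1}dr\,,\qquad \eta=\frac{u^2}{2}+\log\rho\,.
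\]
We write $\tv(f,g)=\tv f+\tv g$. Our assumptions are
\begin{gather}
\log\rho_o,\ u_o\in\BV_{\rm loc}(]0,\infty[)\,,\qquad E_o:=E(\rho_o,u_o)<\infty\,,\label{hyp1}\\
\sup_{0<r<1}\bigl(\log(r^{d-1}\rho_o)-u_o\bigr)<\infty\,.\label{hyp2}
\end{gather}
Condition \eqref{hyp2} holds whenever $\rho_o$ and $u_o$ are bounded near $r=0$.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and assume \eqref{hyp1}, \eqref{hyp2}. Then the Cauchy problem \eqref{euler}, \eqref{data} has a weak solution $(\rho,u)$, defined for all $t\ge0$, with the following properties.
\begin{enumerate}[(i)]
\item For every $T>0$ and $0<a<b$ there is a constant $C$ such that, for all $t\in[0,T]$, the shell
\[
S(t)=\Bigl\{r:\ a\le\int_0^r\rho(t,r')\,(r')^{d-1}dr'\le b\Bigr\}
\]
is contained in $[1/C,C]$ and
\begin{equation}\label{mainest}
\sup_{S(t)}\bigl(|\log\rho|+|u|\bigr)+\tv_{S(t)}(\log\rho,u)\le C\,.
\end{equation}
\item These shells fill a set $\mathcal G=\{(t,r):r>R(t)\}$, where $R\ge0$ is upper semicontinuous, and $\rho=0$ outside $\mathcal G$. The functions $\log\rho$ and $u$ belong to $\BV_{\rm loc}(\mathcal G)$, and
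\begin{equation}\label{entropy}
\bigl(r^{d-1}\rho\eta\bigr)_t+\bigl(r^{d-1}\rho u(\eta+1)\bigr)_r\le0
\end{equation}
in the interior of $\mathcal G$. Moreover, $E(\rho(t),u(t))\le E_o$ for all $t\ge0$.
\item The set $\{t:R(t)>0\}$ is meagre. In particular, $R=0$ on a dense set of times.
\end{enumerate}
\end{theorem}

The variation of the data may be infinite near the origin. The constant in \eqref{mainest} depends on the data only through $E_o$ and through their size and variation in a larger shell.

Three things are not proved: that $R$ vanishes identically, that \eqref{entropy} holds across $r=R(t)$, and that the solution is unique. A possible central cavity also appears in Hoff's existence theorem for the \emph{viscous} isothermal gas \cite{Hoff}. The conservation laws \eqref{weak1}, \eqref{weak2} do hold across $r=R(t)$, and no mass accumulates at the origin.

As in \cite{MMU}, we work with the mass coordinate $x$. By \eqref{hyp1}, the function $m(r)=\int_0^r\rho_o(r')(r')^{d-1}dr'$ is a locally bi-Lipschitz map of $]0,\infty[$ onto itself; let $r_o(x)$ be its inverse. If $r(t,x)$ is the radius of the sphere that encloses the mass $x$, and $p=1/v=r^{d-1}\rho$, the equations become
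\begin{equation}\label{lagr}
v_t-u_x=0\,,\qquad u_t+p_x=\frac{d-1}{r}\,,\qquad r_t=u\,,\quad r_x=v\,.
\end{equation}
Until Section~\ref{sec:conv}, all functions, including the data, are regarded as functions of $x$.

\section{The Riemann Problem}\label{sec:riemann}

In this section we drop the source term from \eqref{lagr}. The characteristic speeds are $-p$ and $p$, and we use the Riemann invariants
\[
w_1=\log p-u\,,\qquad w_2=\log p+u\,.
\]
At a discontinuity, $[\,\cdot\,]$ denotes the right value minus the left one, and the \emph{jump} is the vector $J=(s,y)=([\log p],[u])$. Let
\[
H(\eps)=2\sinh(\eps/2)\,.
\]
On $[0,\infty[$ this function is convex and superadditive, and $H'\ge1$. The wave curves are invariant under translations of the $(\log p,u)$ plane \cite{Nishida}. The jumps of the waves of strength $\eps>0$ are
\[
\begin{array}{llll}
\text{$1$-rarefaction:}&(-\eps,\eps)\,,\qquad&\text{$1$-shock:}&(\eps,-H(\eps))\,,\\
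\text{$2$-rarefaction:}&(\eps,\eps)\,,&\text{$2$-shock:}&(-\eps,-H(\eps))\,.
\end{array}
\]
The reflection $(x,u)\mapsto(-x,-u)$ exchanges the two families.

Solving a Riemann problem means writing $J$ as the sum of a $1$-wave and a $2$-wave. Denote by $L(J)$ the sum of their strengths, and let
\[
\Phi(D,s)=H\Bigl(\frac{D+s}{2}\Bigr)+H\Bigl(\frac{D-s}{2}\Bigr)\,,\qquad D\ge|s|\,.
\]
There are three cases.
\begin{enumerate}[(a)]
\item If $y\ge|s|$, the solution consists of two rarefactions and $L=y$.
\item If $-H(|s|)\le y\le|s|$, it consists of a shock $\eps$ and a rarefaction $\eps'$, with $\eps+\eps'=|s|$ and $\eps'-H(\eps)=y$. Hence $L=|s|$.
\item If $y\le-H(|s|)$, it consists of two shocks of strengths $(L\pm s)/2$, and $\Phi(L,s)=-y$.
\end{enumerate}
Since $\Phi$ increases with $D$, in all cases
\begin{equation}\label{Lmin}
L(J)=\min\bigl\{D\ge|s|:\ -\Phi(D,s)\le y\le D\bigr\}\,.
\end{equation}
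We set $F(J)=L(J)-y$. This is Nishida's functional: a rarefaction contributes nothing to it, and a shock of strength $\eps$ contributes $\eps+H(\eps)$.

\begin{lemma}\label{lem:sub}
For all jumps $J,J'$ we have $F(J+J')\le F(J)+F(J')$ and
\begin{equation}\label{Fbounds}
\max\{0,-y\}\le F(J)\le|y|+\max\{|s|,|y|\}\,.
\end{equation}
\end{lemma}
\begin{proof}
By the superadditivity of $H$, the number $D=L(J)+L(J')$ is admissible in \eqref{Lmin} for $J+J'$. Since $\Phi(D,s)\ge D$, the number $\max\{|s|,|y|\}$ is admissible for $J$. The lower bound is clear.
\end{proof}

\begin{definition}[Composite wave]
A \emph{composite wave} of the second family is a jump with $y<s\le0$; one of the first family is a jump with $y<-s\le0$. An \emph{$i$-front} is a single discontinuity whose jump is either an $i$-rarefaction of strength at most $1$ or a composite wave of the $i$-th family. It travels with speed
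\begin{equation}\label{speed}
\dot x=(-1)^i\sqrt{p_-p_+}\,,
\end{equation}
where $p_\pm$ are the values of $p$ on its two sides. The \emph{defect} of a front is $\zeta=H(|s|)-|y|$.
\end{definition}

By (b) and (c), a composite wave is the sum of a shock of its own family and of a wave of the other family, which we call the \emph{attached} wave. Shocks are the composite waves with $\zeta=0$. Every front satisfies $|s|\le|y|$, so $|y|\le F\le2|y|$ for composite waves. Moreover,
\begin{equation}\label{signs}
\begin{aligned}
&[w_2]\le0\quad\text{across every front that is not a $2$-rarefaction,}\\
&[w_1]\ge0\quad\text{across every front that is not a $1$-rarefaction.}
\end{aligned}
\end{equation}

The next lemma is a version, for composite waves, of the damping estimate for reflected waves in \cite[Section 5]{ABCD}. We shall need its dependence on $|y|$.

\begin{lemma}[Damping]\label{lem:damp}
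Let $J=(s,y)$ be a composite wave, and let $J'$ be a rarefaction of the same family with strength $\beta\le|s|$. Then
\[
F(J+J')\le F(J)-\frac{8\beta}{4+|y|}\,.
\]
\end{lemma}
\begin{proof}
Consider the second family, so that $J+J'=(s+\beta,y+\beta)$. Let $D=L(J)$ and $\theta=4/(4+|y|)$. We must show that $D'=D+(1-2\theta)\beta$ is admissible in \eqref{Lmin} for $J+J'$.

Put $\eps_1=(D+s)/2\ge0$ and $\eps_2=(D-s)/2\ge\beta$. The arguments of $H$ in $\Phi(D',s+\beta)$ are $\eps_1+(1-\theta)\beta$ and $\eps_2-\theta\beta$. Both are nonnegative, so $D'\ge|s+\beta|\ge0>y+\beta$.

There is $\eps\in[0,\eps_2]$ with $H(\eps_1)+H(\eps)=|y|$. Indeed, in case (c) we take $\eps=\eps_2$, and in case (b) we have $\eps_1=0$ and $|y|\le H(\eps_2)$. Then $H'(\eps)\le1+H(\eps)/2\le1+|y|/2$, and convexity gives
\[
\Phi(D',s+\beta)\ge H(\eps_1)+(1-\theta)\beta+H(\eps)-\theta\beta\Bigl(1+\frac{|y|}{2}\Bigr)=|y|-\beta\,.\qedhere
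\]
\end{proof}

The defect measures the errors in the jump and entropy conditions.

\begin{lemma}\label{lem:err}
Every front satisfies
\[
\bigl|\dot x[v]+[u]\bigr|=|\zeta|\,,\qquad\bigl|\dot x[u]-[p]\bigr|=|\dot x\,\zeta|\,,\qquad
-\dot x\Bigl[\frac{u^2}{2}+\log p\Bigr]+[up]\le c\,|\zeta|\,,
\]
where $c$ depends only on upper bounds for $p_\pm$ and $|u_\pm|$.
\end{lemma}
\begin{proof}
For a $2$-front we have $[p]=\dot xH(s)$, $\dot x[v]=-H(s)$ and $|H(s)-y|=|\zeta|$. This gives the two equalities. If $\bar u,\bar p$ denote arithmetic means, the third expression equals
\[
\dot x(\sinh s-s)+(\bar u\dot x-\bar p)\bigl(H(s)-y\bigr)\,.
\]
The first term is nonpositive for a composite wave. For a rarefaction front, $\sinh s-s$ is bounded by a fixed multiple of $H(s)-s=\zeta$.
\end{proof}

\section{Approximate solutions}\label{sec:approx}

Fix an integer $n\ge2$. We confine the gas to the annulus $1/n<r<n$ by two rigid walls, so that $x$ varies in $I_n=[x_-,x_+]=[m(1/n),m(n)]$. The walls are accounted for by symmetry: we extend $p$ as an even function and $u$ as an odd function about $x_\pm$. The extended functions are periodic in $x$, and every step below is performed so as to keep the symmetry.

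For $\nu\in\mathbb N$, let $\tau=(x_+-x_-)/\nu$ and introduce the grid $x_j=x_-+j\tau$. On each cell we replace $(p_o,u_o)$ by its right limit at the midpoint. A second parameter $\sigma\in\,]0,1]$ is chosen in \eqref{sigma}. We omit the indices $n,\nu$, and on $I_n$ we set
\[
r(t,x)=\frac1n+\int_{x_-}^xv(t,x')\,dx'\,,\qquad\rho=\frac{p}{r^{d-1}}\,.
\]

\begin{enumerate}[(i)]
\item At time $t_0=0$ we solve the Riemann problem at each grid point. A shock becomes one front. A rarefaction of strength $\eps$ is split into $\lceil\eps/\sigma\rceil$ equal fronts. At all times, fronts travel with the speed \eqref{speed}.

\item When two fronts of different families meet, they \emph{cross} and keep their jumps. When two fronts of the same family meet, they \emph{merge} into one front of that family, whose jump is the sum of the two. No reflected wave is emitted.

If several fronts meet at one point, we apply these rules one at a time to adjacent pairs in which the left front is not slower than the right one. Mergers are done first, and we stop when the speeds are strictly increasing. Each application counts as one interaction.

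\item Given $t_{k-1}$, we choose $t_k\in[t_{k-1}+\tau/2,\,t_{k-1}+\tau]$ so that at time $t_k$ there is no interaction and no front lies on the grid. At this time we add $(t_k-t_{k-1})g_k$ to $u$, where
\[
g_k(x)=\frac{d-1}{r(t_k,x_j)}\qquad\text{for }x\in\,]x_j,x_{j+1}[\,\subset I_n\,,
\]
and $g_k$ is extended as an odd function. Then we solve, as in (i), the Riemann problems at the grid points and at the composite waves. This \emph{releases} the attached waves. The other fronts are simply prolonged. We stop at the first $t_k\ge n$.
\end{enumerate}

Rule (ii) does produce fronts. Indeed, if two $2$-fronts separate the values $p_0,p_1,p_2$ and merge, then $p_0p_1\ge p_1p_2$, so the sum of their jumps has $s\le0$. Hence at least one of them is composite, and the sum has $y-s<0$. Thus the outcome is a composite wave. In particular, a rarefaction front is born at some time $t_k$ and keeps its strength until it is \emph{absorbed} by a composite wave of its family. Lemma~\ref{lem:damp} applies to every absorption.

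Let $c_k$ be the number of Riemann problems solved at time $t_k$ in one period. Each of them creates at most two composite waves, and rule (ii) does not increase their number. Therefore $c_0\le2\nu$ and $c_{k+1}\le2c_k+2\nu$. There are at most $2n/\tau+1$ steps, so $\sum_kc_k\le\Lambda$ for a number $\Lambda\ge1$ that depends on $n$ and $\nu$ but \emph{not on $\sigma$}. We choose
\begin{equation}\label{sigma}
\sigma=\frac{1}{\nu\Lambda}\,.
\end{equation}

\begin{remark}\label{rem:count}
In one period, each of the following numbers is at most $2\Lambda$: the number of composite waves at a given time, the total number of mergers of two composite waves, and the total number of rarefaction fronts of strength at most $\sigma/2$. For the last one, note that such a front forms a whole fan. Any of these numbers, multiplied by $\sigma$, tends to zero as $\nu\to\infty$. This is the purpose of the composite waves. In the usual scheme every absorbed rarefaction front would emit a new shock.
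\end{remark}

From now on, $C_n$ denotes constants that may depend on $n$ but not on $\nu$. The symbol $o(1)$ denotes quantities that vanish as $\nu\to\infty$, all other parameters being fixed. Fronts are labelled by $\alpha$ and located at $x_\alpha(t)$.

\section{Interactions}\label{sec:inter}

In this section $n$ is fixed, and sums and variations are taken over one period.

\subsection{Decrease of the functional $F$}

The quantity $\sum_\alpha F(J_\alpha)$ is unchanged at crossings. By its definition, it is also unchanged when attached waves are released. It does not increase at mergers, by Lemma~\ref{lem:sub}. By \eqref{Fbounds}, at time $t_k$ the source raises it by at most
\begin{equation}\label{source}
2(t_k-t_{k-1})\bigl|[g_k]\bigr|\qquad\text{at each grid point.}
\end{equation}

\begin{proposition}\label{prop:Cn}
The approximate solution is well defined and has finitely many fronts and interactions. It satisfies
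\[
p+|u|\le C_n\,,\qquad\tv(\log p,u)\le C_n\,.
\]
The total decrease of $F$ at mergers and the total strength of the absorbed rarefactions are at most $C_n$.
\end{proposition}
\begin{proof}
By \eqref{signs}, at every state created in a crossing or in a Riemann problem, $w_i$ does not exceed the larger of its values at the two outer states. Mergers create no state, and $|g_k|\le(d-1)n$. Hence $w_1,w_2\le C_n$, so $p$ and the speeds are bounded. Between two times $t_k$ the number of fronts per period does not grow, so there are finitely many mergers. There are finitely many crossings because the speeds are bounded. Thus $t_k$ can be chosen as required.

Since $g_k$ is monotone on $I_n$, we have $\tv g_k\le4(d-1)n$. By \eqref{source}, both $\sum F(J_\alpha)$ and its total decrease are at most $C_n$. As $\sum y_\alpha=0$,
\[
\tv\log p\le\tv u=2\sum_{\rm composite}|y_\alpha|\le2\sum F(J_\alpha)\le C_n\,.
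\]
Since $u$ is odd, it is bounded. The last claim follows from Lemma~\ref{lem:damp}.
\end{proof}

\subsection{Control of the size of the attached waves}

\begin{proposition}\label{prop:cons}
The total defect $\mathcal Z(t)=\sum_\alpha|\zeta_\alpha|$ satisfies $\int_0^n\mathcal Z\,dt\le C_n/\nu$. Moreover,
\begin{equation}\label{rt}
p\ge1/C_n\,,\qquad|r_t-u|\le\mathcal Z\,,\qquad r(t,x_+)=n+o(1)\,.
\end{equation}
\end{proposition}
\begin{proof}
Rarefaction fronts contribute at most $C_n\sigma^2$ to $\mathcal Z$. Consider the composite waves for $t\in\,]t_k,t_{k+1}[$, and let $B_k$ be the total strength that they absorb in this interval.

Just after $t_k$ they all have $\zeta=0$. When two of them merge, the new defect is at least the sum of the old ones, because $H$ is superadditive. When one of them absorbs a front of strength $\beta$, its defect changes by at most $C_n\beta$. Separating these two contributions, we can write $\zeta=\zeta'+\zeta''$, where $\zeta'\ge0$, the sum $\sum\zeta'$ is nondecreasing in time, and $\sum|\zeta''|\le C_nB_k$. Hence
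\[
\sum_{\rm composite}|\zeta_\alpha(t)|\le\sum_{\rm composite}\zeta_\alpha(t_{k+1}-)+2C_nB_k\,.
\]
If $\zeta>0$ we are in case (b). The attached wave is then a rarefaction of some strength $\eps'$, and $\zeta=H(\eps+\eps')-H(\eps)+\eps'\le C_n\eps'$. So the right-hand side is at most $C_n(A_{k+1}+B_k)$, where $A_{k+1}$ is the total strength of the rarefactions born at $t_{k+1}$.

Every rarefaction front is either absorbed or present at the final time. By Proposition~\ref{prop:Cn}, $\sum_k(A_{k+1}+B_k)\le C_n$. The time steps have length at most $\tau$, and the first claim follows.

Except at finitely many times we have $u=0$ at the walls and $r_t=-\sum_{x_-<x_\alpha<x}\dot x_\alpha[v]_\alpha$. Lemma~\ref{lem:err} then gives $|r_t-u|\le\mathcal Z$, and so $r(t,x_+)=n+o(1)$. In particular the mean of $v$ is at most $C_n$. Together with the bound on $\tv\log p$, this gives $p\ge1/C_n$.
\end{proof}

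\section{Control of the variations away from the origin}\label{sec:var}

We now fix $T>0$ and $0<a<b$. The letter $C$ denotes constants that depend on $T,a,b,d$ and the data, but \emph{neither on $n$ nor on $\nu$}. All statements hold for $n$ large and then $\nu$ large, depending on $n$.

\subsection{The energy along a path}

A \emph{path} is the graph of a continuous, piecewise affine function $\vartheta:I_n\to\,]0,n]$. Along a path, the approximate solution is always evaluated from below, that is, as $t\uparrow\vartheta(x)$. We write $\eta_o=u_o^2/2+\log\rho_o$.

\begin{lemma}\label{lem:energy}
Uniformly over all paths,
\[
\int_{I_n}\bigl(\eta-up\,\vartheta'\bigr)\,dx\le\int_{I_n}\eta_o\,dx+o(1)\,.
\]
\end{lemma}
\begin{proof}
Apply the divergence theorem to the field $(u^2/2+\log p,\ up)$ in the region $0<t<\vartheta(x)$. There is no flux through the walls. By Lemma~\ref{lem:err}, the fronts produce at most $C_n\int\mathcal Z\,dt=o(1)$. The times $t_k$ produce
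\[
\int_{I_n}\ \sum_{t_k<\vartheta(x)}(t_k-t_{k-1})\,g_k(x)\,u(t_k-,x)\,dx+o(1)\,.
\]
For $t\in\,]t_{k-1},t_k[$ we have $\|u(t)-u(t_k-)\|_{L^1(I_n)}\le C_n\tau$ and $|g_k-(d-1)/r|\le C_n\tau$. By \eqref{rt}, the above quantity therefore equals
\[
(d-1)\int_{I_n}\int_0^{\vartheta(x)}\frac{r_t}{r}\,dt\,dx+o(1)=(d-1)\int_{I_n}\log\frac{r(\vartheta(x),x)}{r(0,x)}\,dx+o(1)\,.
\]
Since $\eta=u^2/2+\log p-(d-1)\log r$, the lemma follows.
\end{proof}

Let $V=1/\rho=(r^d/d)_x$ and $\Psi(V)=V-1-\log V\ge0$. Then
\[
\eta=\frac{u^2}{2}+\Psi(V)+1-\Bigl(\frac{r^d}{d}\Bigr)_x\,,\qquad\int_0^\infty\Bigl(\frac{u_o^2}{2}+\Psi(V_o)\Bigr)dx=E_o\,.
\]
Taking $\vartheta$ constant and using $r(t,x_+)=n+o(1)$, we obtain
\begin{equation}\label{en1}
\int_{I_n}\Bigl(\frac{u^2}{2}+\Psi(V)\Bigr)(t,x)\,dx\le E_o+o(1)\,.
\end{equation}
If $\vartheta$ is constant on each side of an interval $[a',b']$, we use $\eta\ge1-(r^d/d)_x$ outside that interval and obtain
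\begin{equation}\label{en2}
\int_{a'}^{b'}\bigl(\eta-up\,\vartheta'\bigr)\,dx\le E_o+b'-a'+\frac{r(\vartheta(a'),a')^d}{d}+o(1)\,.
\end{equation}
Jensen's inequality and \eqref{en1} give
\begin{equation}\label{jensen}
(x-x_-)\,\Psi\Bigl(\frac{r(t,x)^d-n^{-d}}{d\,(x-x_-)}\Bigr)\le\int_{x_-}^x\Psi(V)\,dx'\le E_o+1\,.
\end{equation}
Recall that $x_-\to0$ as $n\to\infty$, and that $\Psi$ blows up at $0$ and at $\infty$. Hence $r$ is bounded above and away from zero on compact intervals of $x>0$, uniformly in $n$, $\nu$ and $t$. Also, $r$ is uniformly large for large $x$.

\subsection{Upper bounds for the Riemann invariants}

\begin{proposition}\label{prop:w}
For $t\in[0,T]$ we have $w_2\le C$ on $[a,b]$ and $w_1\le C$ on $]x_-,b]$. In particular, $p\le C$ on $[a,b]$.
\end{proposition}
\begin{proof}
Let $P=(\bar t,\bar x)$ with $\bar x\in[a,b]$. We may assume that $P$ is not on a front, and that $\bar t$ is neither an interaction time nor one of the $t_k$.

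We draw a curve from $P$ towards the left. Move horizontally until a $2$-rarefaction front is met. Follow that front backwards to its birth, at some time $t_k$. Then move horizontally again, at time $t_k-$, and repeat. Stop when either $x=a/2$ or $t=0$ is reached; this takes finitely many steps.

We examine $w_2$, evaluated from below, as we travel along the curve.
\begin{itemize}
\item On horizontal parts we cross, from right to left, only fronts that are not $2$-rarefactions. By \eqref{signs}, $w_2$ does not decrease.
\item Along a $2$-rarefaction front we see its right state. Between the times $t_k$, this state changes only when we pass from the right to the left of a $1$-front. Again $w_2$ does not decrease.
\item At the birth of the front, $w_2$ is at most its value at the right state of the Riemann problem, because $w_2$ increases across the fan.
\item On passing from $t_k+$ to $t_k-$, $w_2$ decreases by $(t_k-t_{k-1})g_k\le C(t_k-t_{k-1})$.
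\end{itemize}
Therefore $w_2\ge w_2(P)-C$ on the whole curve.

If the curve ends on $t=0$, then $w_2(P)\le C$ by \eqref{hyp1}. Otherwise we extend it horizontally on both sides to a path. On $[a/2,\bar x]$ we have $0\le p\,\vartheta'\le e^{\sigma/2}\le2$, so
\[
\eta-up\,\vartheta'\ge w_2+\frac{u^2}{2}-3|u|-(d-1)\log r\ge w_2(P)-C\,.
\]
By \eqref{en2}, $(\bar x-a/2)(w_2(P)-C)\le C$. This proves the first bound.

For $w_1$, let $\bar x\in\,]x_-,b]$. We draw the mirror curve, which runs to the right along $1$-rarefaction fronts, until $x=b+1$ or $t=0$. The source lowers $w_1$ as time increases, so now $w_1\ge w_1(P)$ on the whole curve. If the curve ends on $t=0$, we use \eqref{hyp1} and \eqref{hyp2}. Otherwise we apply \eqref{en2} to its part over $[b,b+1]$, extended horizontally, and conclude as before.
\end{proof}

\subsection{Spreading of the rarefactions}

For $0\le h\le a/2$ let $K_h=[a-h,b+h]$, and set $f=\sqrt p$. Proposition~\ref{prop:w}, applied to a larger interval, and the bound on $r$ give
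\begin{equation}\label{fbounds}
f\le C\ \text{ near }K_{a/2}\,,\qquad\int_{K_{a/2}}\frac{dx}{f}\le C\Bigl(\int_{K_{a/2}}v\,dx\Bigr)^{1/2}\le C\,.
\end{equation}
No lower bound on $f$ is available yet. We define
\[
\mathcal F(h)=\sup_{t\le T}\sum_{x_\alpha\in K_h}F(J_\alpha)\,,
\]
and we let $\mathcal D(h)$ be the sum of the decreases of $F$ at the mergers that occur in $[0,T]\times K_h$.

By \eqref{speed}, every $i$-front satisfies the exact identity
\begin{equation}\label{ident}
\dot x\,[1/f]=-(-1)^i[f]\,.
\end{equation}
Call \emph{gap} the interval $\Gamma$ between two consecutive $2$-fronts $\alpha$ and $\alpha'$, and define its \emph{width} by $W_\Gamma=\int_\Gamma dx/f$. Let $f^\pm$ denote the values on the two sides of a front. By \eqref{ident}, the $1$-fronts inside $\Gamma$ contribute to $\dot W_\Gamma$ a telescopic sum, equal to $f_\alpha^+-f_{\alpha'}^-$. The two ends contribute $f^+_{\alpha'}-f^-_\alpha$. Hence
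\begin{equation}\label{width}
\dot W_\Gamma=[f]_\alpha+[f]_{\alpha'}\,.
\end{equation}
Thus the width is not affected by the $1$-fronts, however many or strong they are.

\begin{proposition}\label{prop:spread}
Let $0\le h<h'\le a/2$, $\ell=h'-h$, $M\ge1$ and $0<\delta\le1$. Then
\[
\int_0^T\sum_{x_\alpha\in K_h}\bigl|[f]_\alpha\bigr|\,dt\le C\Bigl(\frac1\ell+\frac1\delta+\delta M\,\mathcal D(h')+\frac{\mathcal F(h')}{M}\Bigr)+o(1)\,,
\]
where $C$ does not depend on $h,h',M,\delta$.
\end{proposition}
\begin{proof}
\emph{Step 1: reduction to rarefactions.} Let $h_1=(h+h')/2$. Take a continuous function $0\le\chi\le1$, equal to $1$ on $K_h$ and to $0$ outside $K_{h_1}$. By \eqref{ident},
\[
\frac{d}{dt}\int\frac{\chi}{f}\,dx=\sum_{\rm rarefactions}\chi(x_\alpha)\bigl|[f]_\alpha\bigr|-\sum_{\rm composite}\chi(x_\alpha)\bigl|[f]_\alpha\bigr|\,.
\]
The integral on the left is continuous in time, and bounded by \eqref{fbounds}. So it is enough to estimate the sum over the rarefaction fronts in $K_{h_1}$. We treat the second family; the first is analogous.

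\smallskip
\emph{Step 2: a functional of the widths.} Call a composite wave \emph{weak} if $|y|\le M$ and \emph{strong} otherwise. Call a gap \emph{admissible} if neither of its ends is a weak composite wave. Take $0\le\phi\le1$, equal to $1$ on $K_{h_1}$ and to $0$ outside $K_{h'}$, with $|\phi'|\le2/\ell$. Let $\phi_\Gamma$ be the smaller of the values of $\phi$ at the two ends of $\Gamma$, and set
\[
\mathcal W(t)=\sum_{\Gamma\ \rm admissible}\phi_\Gamma\,\min\{W_\Gamma,\delta\sigma\}\,.
\]
The gaps with $\phi_\Gamma>0$ are disjoint and contained in $K_{h'}$. By \eqref{fbounds}, their widths add up to at most $C$. Hence $0\le\mathcal W\le C$, and at most $C/(\delta\sigma)$ of them have $W_\Gamma\ge\delta\sigma$.

The speeds are bounded in $K_{h'}$. By \eqref{width}, for almost every $t$,
\[
\dot{\mathcal W}\ge-\frac C\ell+\sum_{\substack{\Gamma\ \rm admissible\\ W_\Gamma<\delta\sigma}}\phi_\Gamma\bigl([f]_\alpha+[f]_{\alpha'}\bigr)\,.
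\]
The negative terms in this sum come from strong composite waves in $K_{h'}$. There are at most $\mathcal F(h')/M$ of them, because $F\ge|y|$. Each appears at most twice and has $|[f]|\le C$.

A $2$-rarefaction front in $K_{h_1}$ appears in the sum with weight $1$, through the gap on its right, except in three cases:
\begin{itemize}
\item that gap is not contained in $K_{h_1}$, which concerns at most one front;
\item that gap has $W_\Gamma\ge\delta\sigma$, which concerns at most $C/(\delta\sigma)$ fronts;
\item that gap ends at a weak composite wave, which concerns at most $2\Lambda$ fronts.
\end{itemize}
Every rarefaction front in $K_{h_1}$ has $|[f]|\le C\sigma$. Consequently,
\begin{equation}\label{Wdot}
\sum_{\text{$2$-rarefactions in }K_{h_1}}[f]_\alpha\le\dot{\mathcal W}+C\Bigl(\frac1\ell+\frac1\delta+\frac{\mathcal F(h')}{M}+\sigma\Lambda\Bigr)\,.
\end{equation}

\smallskip
\emph{Step 3: the jumps of $\mathcal W$.} Crossings and mergers of $1$-fronts do not affect $\mathcal W$. At the times $t_k$ the function $f$ is unchanged, and each Riemann problem alters at most two existing gaps. The total loss at these times is at most $2\delta\sigma\Lambda$.

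When two $2$-fronts merge, a gap of zero width disappears. The two neighbouring gaps keep their widths and their weights. So $\mathcal W$ can decrease only if the merger occurs in $K_{h'}$ and the outgoing wave is weak, and then it decreases by at most $2\delta\sigma$. We count these mergers.

By Remark~\ref{rem:count}, at most $4\Lambda$ of them involve two composite waves or a rarefaction front of strength at most $\sigma/2$. In each of the others, a composite wave with $|y|\le M+\sigma\le2M$ absorbs a front of strength larger than $\sigma/2$. By Lemma~\ref{lem:damp}, $F$ then decreases by at least $\sigma/(2M)$. So there are at most $2M\mathcal D(h')/\sigma$ mergers of this kind.

Altogether, the downward jumps of $\mathcal W$ add up to at most $4\delta M\mathcal D(h')+10\sigma\Lambda$. We integrate \eqref{Wdot} over $[0,T]$ and recall that $\sigma\Lambda=1/\nu$.
\end{proof}

\subsection{The local functional}

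\begin{proposition}[Interior estimate]\label{prop:int}
For all $t,t'\in[0,T]$,
\begin{gather}
\sup_{[a,b]}\bigl(|\log p|+|u|\bigr)(t)+\tv_{[a,b]}(\log p,u)(t)\le C\,,\label{int1}\\
\|(p,u)(t)-(p,u)(t')\|_{L^1([a,b])}\le C\bigl(|t-t'|+\tau\bigr)\,.\label{int2}
\end{gather}
\end{proposition}
\begin{proof}
Let $h,h',\ell,h_1$ be as above. Take $0\le\psi\le1$, equal to $1$ on $K_h$ and to $0$ outside $K_{h_1}$, with $|\psi'|\le2/\ell$. Consider
\[
F_\psi(t)=\sum_\alpha\psi(x_\alpha)F(J_\alpha)\,.
\]
By \eqref{hyp1} and \eqref{Fbounds}, $F_\psi(0+)\le C$. On $K_{a/2}$ the function $g_k$ is monotone and bounded by $C$. By \eqref{source}, the total increase of $F_\psi$ at the times $t_k$ is at most $C$. Mergers do not increase $F_\psi$, and those in $K_h$ lower it by $\mathcal D(h)$ in total.

Only composite waves contribute to $F_\psi$. For those in $K_{a/2}$,
\[
F\,|\dot x|\le2\bigl(H(|s|)+|\zeta|\bigr)|\dot x|=2\bigl|[p]\bigr|+2|\dot x\,\zeta|\le C\bigl(|[f]|+|\zeta|\bigr)\,.
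\]
Integrating $\dot F_\psi$ in time and using Proposition~\ref{prop:cons}, we find
\[
\mathcal F(h)+\mathcal D(h)\le C+\frac C\ell\int_0^T\sum_{x_\alpha\in K_{h_1}}\bigl|[f]_\alpha\bigr|\,dt+o(1)\,.
\]

Let $Y(h)=\limsup_{\nu\to\infty}\bigl(\mathcal F(h)+\mathcal D(h)\bigr)$. By Section~\ref{sec:inter}, $Y\le C_n$. We apply Proposition~\ref{prop:spread} to the pair $h_1<h'$, with $\delta=M^{-2}$. This gives a constant $C_1$, independent of $n$, $h$, $h'$ and $M$, such that
\[
Y(h)\le\frac{C_1}{\ell}\Bigl(\frac1\ell+M^2+\frac{Y(h')}{M}\Bigr)\,.
\]
With the choice $M=1+16C_1/\ell$ we get
\[
Y(h)\le\frac{1}{16}\,Y(h')+\frac{C}{(h'-h)^3}\,.
\]
We iterate this inequality, as in \cite{GG}, along the sequence $h^{(j)}=(1-2^{-j})\,a/2$:
\[
Y(0)\le16^{-j}C_n+C\sum_{i<j}\Bigl(\frac{8}{16}\Bigr)^i\,.
\]
Letting $j\to\infty$, we obtain $Y(0)\le C$, with $C$ independent of $n$.

Apply this bound with $[a/2,b+1]$ in place of $[a,b]$. By \eqref{en1} and the bounds on $r$, for each $t$ there are points $a'\in[a/2,a]$ and $b'\in[b,b+1]$ where $|\log p|+|u|\le C$. Then
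\[
\tv_{[a',b']}\log p\le\tv_{[a',b']}u=u(b')-u(a')+2\sum_{\text{composite in }]a',b'[}|y_\alpha|\le C\,.
\]
This proves \eqref{int1}. Estimate \eqref{int2} follows, because the speeds and the functions $g_k$ are bounded near $[a,b]$.
\end{proof}

\section{The convergence of the algorithm}\label{sec:conv}

\subsection{The solutions in the annuli}

Fix $n$ and let $\nu\to\infty$. By Section~\ref{sec:inter} and Helly's theorem \cite{Bressan}, a subsequence of the approximate solutions converges in $L^1(I_n)$, for every $t\in[0,n]$, to a pair $(p^n,u^n)$ that is Lipschitz in time with values in $L^1$. The radii converge uniformly to a Lipschitz function $r^n$, with $r^n(t,x_-)=1/n$ and $r^n(t,x_+)=n$.

By Lemma~\ref{lem:err} and Proposition~\ref{prop:cons}, the limit solves \eqref{lagr} with the given data. The computation of Lemma~\ref{lem:energy}, carried out with a Lipschitz weight $\Theta\ge0$ on $[0,T]\times I_n$, gives
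\begin{equation}\label{entn}
\int_{I_n}\eta^n\,\Theta\,dx\,\Big|_{t=0}^{t=T}\le\int_0^T\!\!\int_{I_n}\bigl(\eta^n\Theta_t+u^np^n\Theta_x\bigr)\,dx\,dt\,.
\end{equation}
The estimates of Section~\ref{sec:var} pass to the limit, without the terms $o(1)$ and $\tau$.

We need one more estimate, in order to prevent a vanishing mass of gas from carrying a finite flux of momentum. Cubic bounds of this type are known for $\gamma>1$; see \cite{LW,Schrecker}.

\begin{lemma}\label{lem:cubic}
For every $T>0$ and $0<r_1<r_2$ there is a constant $C$ such that, for all large $n$,
\[
\iint_{\{t<T,\ r_1<r^n<r_2\}}|u^n|^3\,dx\,dt\le C\,.
\]
\end{lemma}
\begin{proof}
We omit the index $n$. By \eqref{jensen} there is $b$, independent of $n$, such that $r<r_2$ implies $x<b$. By \eqref{en1},
\[
\int_{x_-}^b\bigl(|\eta|+V\bigr)\,dx\le C\,.
\]
In \eqref{entn} take $\Theta=\chi(r(t,x))$, where $\chi=r_2-r_1$ for $r\le r_1$, $\chi'=-1$ on $]r_1,r_2[$, and $\chi=0$ for $r\ge r_2$. Since $r_t=u$ and $p\,r_x=1$, we obtain
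\[
\iint_{\{t<T,\ r_1<r<r_2\}}u\,(\eta+1)\,dx\,dt\le C\,.
\]
Where $u\ge0$, Young's inequality gives
\[
u(\eta+1)\ge\frac{u^3}{2}-u\log^+V\ge\frac{u^3}{4}-CV\,.
\]
Where $u<0$, we use the bound $w_1\le C$ of Proposition~\ref{prop:w}. For $r>r_1$ it gives $|u|\le C+\log V$. Hence $\log V\ge-C$ and
\[
|u|^3+|u(\eta+1)|\le C(1+\log^+V)^3\le C(1+V)\,.
\]
In both cases $u(\eta+1)\ge|u|^3/4-C(1+V)$, and the lemma follows.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:main} and a comparison}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:int} and a diagonal argument, along a subsequence $(p^n,u^n)\to(p,u)$ in $L^1_{\rm loc}(]0,\infty[)$ for every $t\ge0$. Also, $r^n\to r$ locally uniformly on $[0,\infty[\,\times\,]0,\infty[$. The limit solves \eqref{lagr} for $x>0$, with $r(0,\cdot)=r_o$. It satisfies \eqref{int1}, \eqref{int2} and the inequality $\eta_t+(up)_x\le0$.

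Let $R(t)=\inf_{x>0}r(t,x)$. As an infimum of continuous functions, $R$ is upper semicontinuous. The map $(t,x)\mapsto(t,r(t,x))$ is a locally bi-Lipschitz homeomorphism of $[0,\infty[\,\times\,]0,\infty[$ onto $\mathcal G=\{r>R(t)\}$. We use it to transfer $\rho=p/r^{d-1}$ and $u$ to $\mathcal G$, and we set $\rho=u=0$ elsewhere. Then
\begin{equation}\label{change}
\rho\,r^{d-1}dr=dx\,,\qquad S(t)=[r(t,a),r(t,b)]\,.
\end{equation}
Statement (i) and the regularity in (ii) follow from Proposition~\ref{prop:int} and the bounds on $r$. Inequality \eqref{entropy} follows by testing $\eta_t+(up)_x\le0$ with $\varphi(t,r(t,x))$, where $\varphi\ge0$ has compact support in the interior of $\mathcal G$.

\smallskip
\emph{Energy.} We use Fatou's lemma in \eqref{en1} for $x>\mu$, and the first inequality of \eqref{jensen} for $x<\mu$:
\[
\int_\mu^\infty\Bigl(\frac{u^2}{2}+\Psi(V)\Bigr)dx+\mu\,\Psi\Bigl(\frac{r(t,\mu)^d}{d\mu}\Bigr)\le E_o\,.
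\]
As $\mu\to0$, the lower limit of the second term is at least $R(t)^d/d$. This is the contribution of the interval $]0,R(t)[$ to $E$. Hence $E(\rho(t),u(t))\le E_o$.

\smallskip
\emph{Mass.} For almost every $x$, the function $t\mapsto\varphi(t,r(t,x))$ is Lipschitz with derivative $\varphi_t+u\varphi_r$. Integrating in $t$ and $x$ and using \eqref{change}, we obtain \eqref{weak1}.

\smallskip
\emph{Momentum.} Assume first that $\varphi$ vanishes near $r=0$. For large $n$, the function $\varphi(t,r^n(t,x))$ vanishes near the walls. Using it as a test function in the second equation of \eqref{lagr}, we find
\begin{equation}\label{mom}
\iint\Bigl(u\varphi_t+(u^2+1)\varphi_r+\frac{d-1}{r}\varphi\Bigr)dx\,dt+\int u_o\,\varphi(0,r_o)\,dx=0
\end{equation}
with $u^n,r^n$ in place of $u,r$. On $\{x>\mu\}$ we pass to the limit by bounded convergence. By Lemma~\ref{lem:cubic} and H\"older's inequality, the set $\{x<\mu\}$ contributes at most $C\mu^{1/3}$ for $\mu\le1$, uniformly in $n$. Letting $\mu\to0$, we obtain \eqref{mom} for the limit.

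If we only know that $\varphi(t,0)=0$, we multiply $\varphi$ by $\omega(r/\eps)$, where $\omega$ is smooth, vanishes on $[0,1]$ and equals $1$ on $[2,\infty[$. Since $|\varphi|\le Cr$, the integrands in \eqref{mom} are bounded by $C(1+u^2)$, on a bounded set of $(t,x)$ that does not depend on $\eps$. They converge as $\eps\to0$, because $r(t,x)>0$ for $x>0$. Thus \eqref{mom} holds for $\varphi$, and by \eqref{change} it coincides with \eqref{weak2}.

\smallskip
Finally, the sets $\{R\ge1/j\}$ are closed, and they have empty interior by Lemma~\ref{lem:cavity} below. This proves (iii).
\end{proof}

We close by comparing Theorem~\ref{thm:main} with the earlier results. The variation estimate of \cite{MMU} corresponds to Proposition~\ref{prop:Cn}. It involves the variation of $(d-1)/r$, which is of order $n$ for a core of radius $1/n$. In the present proof that estimate serves only to show that $Y$ is finite and that the scheme is consistent, and the constant $C_n$ disappears in the iteration. In view of the blow-up found in \cite{JT}, the restriction $a>0$ in \eqref{mainest} is natural.

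The solutions of \cite{CP,Schrecker,CW}, for $\gamma>1$, satisfy the same weak formulation or a restricted form of it, and are controlled in integral norms. For $\gamma=1$, Theorem~\ref{thm:main} gives existence together with pointwise bounds, absence of vacuum and bounded variation on every material shell. On the other hand, those papers admit initial data with vacuum and with no bound on the variation, which \eqref{hyp1} excludes.

\appendix
\section{On the cavity}\label{app}

We show that the pressure drives the gas into a cavity too fast for the cavity to last.

\begin{lemma}\label{lem:cavity}
Let $r_1>0$. There is no open interval of times on which $R\ge r_1$.
\end{lemma}
\begin{proof}
Assume that $R\ge r_1$ on a bounded open interval $\mathcal T$, and let $r_2=\sup_{t\in\mathcal T}r(t,1)$. Take $\omega\in C_c^\infty(\mathcal T)$, and take $\chi\in C_c^\infty(]0,\infty[)$ equal to $1$ on $[r_1,r_2]$. For $\varphi=\omega(t)\chi(r)$, identity \eqref{mom} reads
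\begin{equation}\label{Theta}
\iint\Bigl(u\,\Theta_t+p\,\Theta_x+\frac{d-1}{r}\,\Theta\Bigr)dx\,dt=0\,,
\end{equation}
where $\Theta=\omega(t)\chi(r(t,x))$. This function equals $\omega(t)$ for $x\le1$. By \eqref{lagr}, identity \eqref{Theta} also holds for every Lipschitz $\Theta$ with compact support in $\mathcal T\times\,]0,\infty[$. By linearity, it holds for $\Theta=\omega(t)\phi(x)$, where $0<\mu<1$ and
\[
\phi(x)=\max\Bigl\{0,\ \min\Bigl\{\frac1\mu,\frac1x\Bigr\}-1\Bigr\}\,.
\]
Put $k=\log(1/\mu)=\int_0^1\phi\,dx$. The Cauchy--Schwarz inequality gives
\[
k^2=\Bigl(\int_\mu^1\frac{dx}{x}\Bigr)^2\le\int_\mu^1\frac{p}{x^2}\,dx\int_\mu^1v\,dx\le r_2\int_\mu^1\frac{p}{x^2}\,dx\,.
\]
The function $Q(t)=k^{-1}\int_0^1\phi\,r\,dx$ takes values in $[0,r_2]$ on $\mathcal T$. By \eqref{Theta} and $r_t=u$, it satisfies
\[
Q''=\frac1k\Bigl(-\int_\mu^1\frac{p}{x^2}\,dx+(d-1)\int_0^1\frac{\phi}{r}\,dx\Bigr)\le-\frac{k}{r_2}+\frac{d-1}{r_1}
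\]
in the sense of distributions on $\mathcal T$. This is impossible for large $k$.
\end{proof}

\end{document}
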